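\documentclass[11pt,oneside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{ThmA}{Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Prop]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\pr}{pr}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
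\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fM}{\mathfrak{M}}

\title[Irreducibility of moduli spaces]{The irreducibility of moduli spaces on Gushel--Mukai threefolds and quartic double solids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Moduli spaces of semistable objects in the Kuznetsov component of a Gushel--Mukai threefold or a quartic double solid are known to be nonempty. We prove that all of them are connected, and that those of dimension at least six are irreducible and normal. The threefold need not be general and the class need not be primitive. A refinement of Mukai's diagonal argument reduces the problem to the nonconstancy of the Abel--Jacobi map on each component, which we prove using K3 surfaces and matrix factorisations. We then show that the Kodaira dimension is ten for all but finitely many primitive classes.
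\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Kuznetsov component of a complex Fano threefold $X$ is what remains of $D^b(X)$ after a few exceptional bundles are removed. It carries Bridgeland stability conditions \cite{BLMS}, whose moduli spaces play for $X$ the role that moduli of vector bundles play for a curve. We study two families: quartic double solids, which are double covers of $\PP^3$ branched along a smooth quartic, and Gushel--Mukai (GM) threefolds, which are the smooth Fano threefolds of Picard rank one, index one and degree ten. In both cases the Serre functor of the Kuznetsov component is $\tau[2]$ for an involution $\tau$, as for an Enriques surface.

Perry--Pertusi--Zhao proved that these moduli spaces are nonempty. They raised the problem of determining their number of irreducible components, their singularities, their Kodaira dimension and their map to the intermediate Jacobian \cite[\S1.4]{PPZ}. To our knowledge, even connectedness has been established only for some spaces of small dimension. The closest results are the following.
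\begin{itemize}
\item For general $X$, the two-dimensional spaces are irreducible surfaces, such as the Fano surface of lines or the minimal model of the Fano surface of conics \cite{PY,JLLZ}.
\item For a general quartic double solid, the three-dimensional spaces are connected but have two irreducible components \cite{APR}.
\item For cubic threefolds, Li--Lin--Pertusi--Zhao proved that all moduli spaces are irreducible \cite{LLPZ}. They left the quartic double solid for future work.
\end{itemize}

The usual methods do not apply directly. For Enriques surfaces one lowers the rank by Fourier--Mukai transforms \cite{Yos}, but our numerical Grothendieck group is a definite lattice, so that there are infinitely many orbits of primitive classes and no class can be made smaller. For K3 surfaces and cubic threefolds one uses Mukai's observation that a Chern class of the Ext complex detects the diagonal. Here it also detects the graph of $\tau$, and in odd dimension the two contributions cancel.

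\subsection{The main result}\hfill

Let $X$ be a GM threefold or a quartic double solid, with Kuznetsov component $\cK$. For a nonzero class $v\in K_{\mathrm{num}}(\cK)$, let $M(v)$ be the moduli space of objects of class $v$ that are semistable for a Serre-invariant stability condition. It is a proper algebraic space. Throughout, we write
$$
n=-\chi(v,v).
$$
This is a positive integer and a sum of two squares.

\begin{ThmA}\label{A}
For every $X$ and every $v\ne0$, the space $M(v)$ is connected, of pure dimension $n+1$. If $n\ge5$, then it is irreducible and normal.
\end{ThmA}

\begin{Rem}
The second assertion omits the twelve classes with $n\in\{1,2,4\}$, and we do not count their irreducible components for arbitrary $X$. The bound cannot be lowered: irreducibility fails for $n=2$ by \cite{APR}, and normality fails for $n=4$ by Remark \ref{four}.
\end{Rem}

\begin{Rem}
Theorem \ref{A} also holds for GM fivefolds, whose Kuznetsov components are equivalent to those of GM threefolds; see \cite[Remark 1.5]{PPZ}.
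\end{Rem}

Let $(J,\Theta)$ be the principally polarised intermediate Jacobian of $X$, which has dimension ten. Our second result addresses the other questions of Perry--Pertusi--Zhao for primitive classes.

\begin{ThmA}\label{B}
Let $X$ be arbitrary and let $v$ be primitive with $n\ge5$. Let $\AJ:M(v)\to J$ be the Abel--Jacobi map.
\begin{itemize}
\item[(i)] The space $M(v)$ has at worst canonical hypersurface singularities.
\item[(ii)] Its canonical class is numerically equivalent to $2\AJ^*\Theta$, and its Kodaira dimension is $\dim\AJ(M(v))$.
\item[(iii)] If $n>162$, then $\AJ$ is surjective, so that the Kodaira dimension is ten.
\end{itemize}
\end{ThmA}

The bound in (iii) is not meant to be optimal.

\subsection{The method of proof}\hfill

A dimension count gives normality, and shows that it suffices to prove connectedness for very general $X$. For such $X$ we let the test object in Mukai's argument move along a curve. This produces a second invariant, which is an endomorphism of $H^3(X,\QQ)$. Since $\tau$ acts on $H^3(X,\QQ)$ by $-1$, the diagonal and the graph of $\tau$ add up in the second invariant exactly when they cancel in the first. It remains to exclude connected components on which the Abel--Jacobi map is constant, and this is the main difficulty.

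On such a component, every anticanonical section of $X$ acts trivially on the general object. The null-homotopies define a quadratic form, which is constant along the component by properness. For a GM threefold, a zero of this form gives a K3 surface from which all these objects are induced, and the Hodge index theorem shows that there are too few induced objects. For a quartic double solid, we show that the form vanishes. This produces a rational curve joining $E$ to $\tau E$, which is incompatible with a numerically trivial canonical class.

\subsection{Relation to other work}\hfill

We rely on \cite{PPZ} for nonemptiness and for the description of singular points through a K3 category. Lemma \ref{fixed} is an analogue of results of Yamada \cite{Yam} for Enriques surfaces. The diagonal argument is due to Mukai \cite{Muk}; we follow the form given to it by Markman \cite{Mar} and Kaledin--Lehn--Sorger \cite{KLS}, including the induction of \cite{KLS} on divisibility. The description of differential forms by Atiyah classes follows Kuznetsov--Markushevich \cite{KM}. Functors between the Kuznetsov components of a GM variety and of its hyperplane section were studied in \cite{FGLZ}, and transporting a t-structure along an adjunction is an idea of Polishchuk \cite{Pol}. The higher homotopies in \S\ref{sQDS} are those of Shamash and Eisenbud \cite[\S7]{Eis}. The extensions in Section \ref{sKod} come from \cite{LLPZ}.

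\section{Kuznetsov components and their moduli spaces}

In this section, we recall the facts that we need about $M(v)$ and study its singularities.

\subsection{Moduli spaces}\label{sfacts}\hfill

The category $\cK$ is defined by $D^b(X)=\langle\cK,\cO,\cO(1)\rangle$ for a quartic double solid. For a GM threefold it is defined by $D^b(X)=\langle\cK,\cO,\cU^\vee\rangle$, where $\cU$ is pulled back from the tautological bundle of $\mathrm{Gr}(2,5)$. We use the following facts; see \cite{PPZ} for (a) and (b), and \cite[\S21 and \S26]{BLMNPS} for (c).
\begin{itemize}
\item[(a)] The Serre functor of $\cK$ is $\tau[2]$, where $\tau$ generates a $\ZZ/2$-action on the enhanced category. The form $(v,w)=-\chi(v,w)$ identifies $K_{\mathrm{num}}(\cK)$ with the Euclidean lattice $\ZZ^2$, on which $\tau$ acts trivially.
\item[(b)] There is a Serre-invariant stability condition, unique up to $\widetilde{\mathrm{GL}}{}_2^+(\mathbb{R})$, and $\tau$ preserves semistability and phases. The stack $\fM(v)$ of semistable objects of class $v$ and fixed phase is nonempty and of finite type, and has a proper good moduli space $M(v)$.
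\item[(c)] Stability is an open condition. For a smooth family of threefolds over a curve, the stacks $\fM(v)$ form a relative moduli stack whose good moduli space is proper over the curve.
\end{itemize}
If $E$ and $F$ are semistable of the same phase, then
\begin{equation}\label{serre}
\Ext^i(E,F)=0\ \text{ for }i\notin\{0,1,2\},\qquad \Ext^2(E,F)=\Hom(F,\tau E)^\vee.
\end{equation}

A \emph{family} over $T$ is a perfect complex on $T\times X$ defining a morphism $T\to\fM(v)$. Over the stable locus, $\fM(v)\to M(v)$ is a $\mathbb{G}_m$-gerbe. By Tsen's theorem, every morphism from a smooth curve to the stable locus comes from a family. Moreover, a proper irreducible subspace of the stable locus has a generically finite cover by a smooth projective variety carrying a family: take a projective resolution, and then a smooth multisection of a Severi--Brauer scheme representing the gerbe.

\subsection{Objects induced from K3 categories}\hfill

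By a \emph{K3 category} $\cD$ we mean the derived category of a projective K3 surface or the Kuznetsov component of a GM fourfold. Its Serre functor is $[2]$, and $\langle\ ,\ \rangle=-\chi$ is an even form of signature $(2,\ast)$ on $K_{\mathrm{num}}(\cD)$. An object $G$ is a \emph{brick} if $\End(G)=\CC$ and $\Ext^{<0}(G,G)=0$. A brick of class $\delta$ has $\ext^1(G,G)=\delta^2+2$.

\begin{Lem}\label{hodge}
Let $\Phi:\cK\to\cD$ be a Fourier--Mukai functor to a K3 category, with right adjoint $\Psi$, such that $\Psi\Phi$ acts as $2$ on $K_{\mathrm{num}}(\cK)$.
\begin{itemize}
\item[(i)] If $\Psi\delta=v$, then $\delta^2\le2\lfloor n/4\rfloor$. If $\delta^2=n/2$, then $2\delta=\Phi v$.
\item[(ii)] The stable points of $M(v)$ of the form $\Psi G$, with $G$ a brick, lie in countably many closed subsets of dimension at most $2\lfloor n/4\rfloor+2$.
\end{itemize}
\end{Lem}
\begin{proof}
We have $\langle\Phi u,\Phi u'\rangle=2(u,u')$, so the image of $\Phi$ spans a positive plane, whose orthogonal complement is negative definite. Since $\langle\Phi u,\delta\rangle=(u,v)$, the projection of $\delta$ to this plane is $\frac12\Phi v$, of square $n/2$. As $\delta^2$ is even, (i) follows. Bricks are parametrised by countably many algebraic spaces of finite type with tangent spaces $\Ext^1(G,G)$, and $\Psi$ takes families to families. This gives (ii).
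\end{proof}

The equivariant category $\cK^{\ZZ/2}$ is a K3 category \cite[\S1.3]{PPZ}. The forgetful functor $\pi_*:\cK^{\ZZ/2}\to\cK$ has a two-sided adjoint $\pi^*$, and $\pi_*\pi^*E=E\oplus\tau E$. Thus Lemma \ref{hodge} applies to $(\pi^*,\pi_*)$. Call a stable object $E$ \emph{fixed} if $\tau E\cong E$. A fixed object is of the form $\pi_*G$, for a brick $G$ which is stable for the induced stability condition. Such objects $G$ form a smooth space, which is an \'etale double cover of the locus of fixed objects \cite[Theorem 1.8]{PPZ}.

\subsection{Singularities}\hfill

By \eqref{serre}, the space $M(v)$ is smooth of dimension $n+1$ at every stable object that is not fixed.

\begin{Lem}\label{fixed}
Let $E=\pi_*G\in M(v)$ be fixed, and let $\delta$ be the class of $G$. Then $M(v)$ has at $E$ a hypersurface singularity of dimension $n+1$, whose Hessian has rank
$$
n-\delta^2\ge n-2\lfloor n/4\rfloor.
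$$
\end{Lem}
\begin{proof}
We have $\ext^2(E,E)=1$ and $\ext^1(E,E)=n+2$. Thus $M(v)$ is locally defined in $\Ext^1(E,E)$ by one function, with leading term $\xi\mapsto\xi\circ\xi$. Let $E_\xi$ be the first order deformation given by $\xi$. The linear form $\xi'\mapsto\xi\xi'+\xi'\xi$ is the connecting map $\Ext^1(E,E)\to\Ext^2(E,E)$ of the complex $\RHom(E_\xi,E_\xi)$ over $\CC[\epsilon]/\epsilon^2$. By Serre duality it is dual to the connecting map $\Hom(E,\tau E)\to\Ext^1(E,\tau E)$ of $\RHom(E_\xi,\tau E_\xi)$. The latter vanishes exactly when the isomorphism $E\cong\tau E$ lifts, that is, when $\xi$ is $\ZZ/2$-invariant. The kernel of the Hessian is therefore $\Ext^1(G,G)$, of dimension $\delta^2+2$. By Lemma \ref{hodge} the rank is at least $n-2\lfloor n/4\rfloor>0$; in particular, the function is nonzero.
\end{proof}

If the Hessian has rank at least three, then the singular locus has codimension at least two. In that case the singularity has an $A_1$ surface section, so it is rational, and being Gorenstein it is canonical. By Lemma \ref{fixed}, this always happens when $n\ge5$.

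\begin{Prop}\label{normal}
The stack $\fM(v)$ is a local complete intersection of pure dimension $n$, with dense stable locus. Hence $M(v)$ has pure dimension $n+1$. If $n\ge5$, then $M(v)$ is normal.
\end{Prop}
\begin{proof}
By deformation theory, every component of $\fM(v)$ has dimension at least $-\chi(v,v)=n$, and the stack is a local complete intersection if equality holds everywhere.

Write $v=mv_0$ with $v_0$ primitive, and $n_0=(v_0,v_0)$. Consider objects with a filtration $0=E_0\subset\dots\subset E_r$, where $r\ge2$, whose factors $A_i$ are stable of classes $k_iv_0$. Put $e_{ij}=\ext^2(A_j,A_i)$, which is $1$ if $A_i\cong\tau A_j$ and $0$ otherwise. Given $E_{j-1}$ and $A_j$, the stack of extensions has dimension
$$
\ext^1(A_j,E_{j-1})-\hom(A_j,E_{j-1})\le\sum_{i<j}(k_ik_jn_0+e_{ij}).
$$
The stack of tuples $(A_i)$ has dimension $\sum k_i^2n_0$. Stratify it so that the $e_{ij}$ are constant on strata. A stratum of codimension $c$ then contributes to $\fM(v)$ a locus of dimension at most
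$$
n-c-\sum_{i<j}(k_ik_jn_0-e_{ij}).
$$
All the summands are nonnegative. If $e_{ij}=1$ for some $i<j$, then $A_i$ determines $A_j$, so that $c\ge k_j^2n_0+1\ge2$. Otherwise the sum is at least $(m-1)n_0$, which is positive, and equals $1$ only if $n=4$.

Thus the strictly semistable locus has dimension at most $n-1$, which proves the first two assertions. For $n\ge5$, this locus and the locus of fixed objects both have codimension at least two. By Serre's criterion $\fM(v)$ is normal, and so is its good moduli space.
\end{proof}

\begin{Rem}\label{four}
Let $X$ be general, let $(w,w)=1$, and let $E\in M(w)$ not be fixed. The stable object $\pi^*E$ moves in a four-dimensional family, so a general deformation $G$ of it is not of the form $\pi^*E'$. Then $\pi_*G$ is stable, since a subobject $E'$ of class $w$ would give an isomorphism $\pi^*E'\to G$. Hence the fivefold $M(2w)$ is singular along a divisor.
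\end{Rem}

We call a connected component $N\subset M(v)$ \emph{mild} if all its points are stable and the Hessian has rank at least three at each fixed point. Such an $N$ is irreducible and normal, with canonical singularities. We write $N^\circ$ for its smooth locus, which is the complement of the fixed points. Every holomorphic function on $N^\circ$ is constant.

\section{Nonconstancy of the Abel--Jacobi map}

In this section, we show that the Abel--Jacobi map cannot be constant on a mild component. The two families of threefolds are treated separately in \S\ref{sGM} and \S\ref{sQDS}.

\subsection{The canonical class}\hfill

Fix $E_0$ of class $v$, and let $\AJ(E)\in J$ be the Abel--Jacobi invariant of $c_2(E)-c_2(E_0)$. It varies holomorphically in a family $\cE$ over a smooth projective variety $T$. Up to sign, the induced map on $H_1(T,\QQ)$ is given by the K\"unneth component
$$
\gamma(\cE)\in H^1(T,\QQ)\otimes H^3(X,\QQ)
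$$
of $\ch_2(\cE)$. This class is unchanged when $\cE$ is twisted by a line bundle on $T$. We call a connected component of $M(v)$ \emph{inert} if $\gamma(\cE)=0$ for every family $\cE$ over a smooth projective curve mapping to it.

Let $\pr:D^b(X)\to\cK$ be the right adjoint of the inclusion. Comparing Serre functors gives
\begin{equation}\label{proj}
\pr(E\otimes K_X)=\tau E[-1]\qquad(E\in\cK).
\end{equation}

\begin{Lem}\label{can}
Let $\cE$ be a family over a smooth projective curve $C$.
\begin{itemize}
\item[(i)] We have $\gamma(\tau\cE)=-\gamma(\cE)$.
\item[(ii)] If all members of $\cE$ are stable, then the canonical bundle of $M(v)$ has degree $2\deg\AJ^*\Theta$ on $C$.
\end{itemize}
\end{Lem}
\begin{proof}
By \eqref{proj}, the complexes $\tau\cE[-1]$ and $\cE\otimes K_X$ differ by external products of complexes on $C$ with bundles on $X$. Neither these products nor the twist by $K_X$ affect $\gamma$. This proves (i).

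The stable locus is a local complete intersection of the expected dimension, so its canonical bundle pulls back to $\det\RHom_X(\cE,\cE)$. The odd cohomology of $X$ is $H^3$, and we may write
$$
\ch(\cE)=\ch(v)+\gamma(\cE)+[\mathrm{pt}]\otimes\ch(\beta).
$$
Here $\beta\in K_{\mathrm{num}}(\cK)_\QQ$, because the direct image of $\cE$ on $X$ lies in $\cK$. By Grothendieck--Riemann--Roch, the degree is
$$
\chi(v,\beta)-\chi(\beta,v)+\int_{C\times X}\gamma(\cE)^2=\int_{C\times X}\gamma(\cE)^2.
$$
Expanding in a symplectic basis of $H^3(X,\ZZ)$ shows that the integral is $\pm2\deg\AJ^*\Theta$. It is nonnegative by the Hodge--Riemann relations, as $\gamma(\cE)$ is a primitive real $(2,2)$-class.
\end{proof}

\subsection{The action of anticanonical sections}\hfill

A section $s\in H^0(X,K_X^{-1})$ gives a morphism $E\otimes K_X\to E$. By \eqref{proj}, it induces a natural transformation
$$
\eta_s(E):\tau E[-1]\longrightarrow E\qquad(E\in\cK).
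$$

\begin{Lem}\label{eta}
Let $N$ be a mild inert component. Then $\eta_s(E)=0$ and $\eta_s(\tau E)=0$ for all $E\in N^\circ$ and all $s$.
\end{Lem}
\begin{proof}
The component $\tau N$ is also mild and inert, so it suffices to treat $E$. Let $\pr'$ be the left adjoint of the inclusion of $\cK$, so that $\tau\pr'[2]\cong\pr(-\otimes K_X)[3]$. Consider the composite
$$
\mathrm{id}\longrightarrow\pr'\xrightarrow{\ \tau\eta_s[1]\ }\tau\pr'[1]\cong\pr(-\otimes K_X)[2]\longrightarrow(-\otimes K_X)[2].
$$
Its value on $E$ is zero if and only if $\eta_s(E)=0$. All these arrows are defined on Fourier--Mukai kernels, so the composite is an element of
$$
\Hom(\cO_\Delta,\Delta_*K_X[2])\cong H^2(K_X)\oplus H^1(T_X\otimes K_X)\oplus H^0(\Lambda^2T_X\otimes K_X).
$$
This is the Hochschild--Kostant--Rosenberg isomorphism, given by contraction with the exponential of the universal Atiyah class \cite{Cal}. The outer summands vanish. Thus the value on $E$ is the contraction of $\At(E)$ with some $\omega\in H^1(T_X\otimes K_X)$. Up to sign, its Serre pairing with $\xi\in\Ext^1(E,E)$ is the pairing of $\omega$ with
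$$
\tr(\xi\circ\At(E))\in H^2(X,\Omega^1_X).
$$

Since $N$ is proper and smooth at $E$, there is a family $\cE$ over a smooth projective curve $C$ whose Kodaira--Spencer map sends some tangent vector to $\xi$. The class $\ch_2(\cE)$ is a nonzero multiple of $\tr(\At(\cE)^2)$. Its component in $H^0(\Omega^1_C)\otimes H^2(\Omega^1_X)$, evaluated on that tangent vector, is therefore a nonzero multiple of $\tr(\xi\circ\At(E))$. This component vanishes because $\gamma(\cE)=0$. As $\xi$ is arbitrary, $\eta_s(E)=0$.
\end{proof}

\subsection{Gushel--Mukai threefolds}\label{sGM}\hfill

Let $X$ be a general GM threefold. It is a quadric section of a smooth fourfold $W=\mathrm{Gr}(2,5)\cap\PP^7$, and $K_X^{-1}=\cO(1)$. For a nonzero linear form $s$ on $\PP^7$, put $S=X\cap\{s=0\}$ and $V=W\cap\{s=0\}$, and let $j:S\to X$ be the inclusion. Let $\hat\cK\subset D_{qc}(X)$ be the localising subcategory generated by $\cK$. The functor $\Phi=j^*:\hat\cK\to D_{qc}(S)$ has the right adjoint $\Psi=\pr j_*$, which commutes with direct sums. For $E\in\cK$ there is a triangle
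\begin{equation}\label{monad}
\tau E[-1]\xrightarrow{\eta_s(E)}E\longrightarrow\Psi\Phi E\longrightarrow\tau E.
\end{equation}

\begin{Lem}\label{cons}
If $S$ and $V$ are smooth, then $\Psi G=0$ implies $G=0$. Consequently, $\Phi(\cK)$ generates $D^b(S)$ as a thick subcategory.
\end{Lem}
\begin{proof}
Write $\cB=\langle\cO,\cU^\vee\rangle$ on any of our varieties. By \cite[\S6.1]{Kuz} and Serre duality, we have
$$
D^b(W)=\langle\cB,\cB(1),\cB(2)\rangle,\quad D^b(V)=\langle\cB,\cB(1)\rangle,\quad D^b(X)=\langle\cB(-1),\cK\rangle.
$$
If $\Psi G=0$, then $j_*G$ lies in the localising subcategory generated by $\cB(-1)=\langle\cO(-1),\cU\rangle$. This is the derived category of a Kronecker quiver, and it is the same on $X$ and on $W$. Hence $j_*G=B|_X$, where $B$ is a direct sum of shifts of two-term complexes $\varphi:P_1\to P_0$ on $W$, each term being a direct sum of copies of $\cO(-1)$ and $\cU$.

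The morphism $s:B\to B(1)$ restricts to zero on $X$. Since $\Hom_W(B,B(-1))=0$, it is zero on $W$. So $s$ annihilates the cohomology sheaves of $B$. Each $\ker\varphi$ is torsion-free and therefore vanishes, and each $\operatorname{coker}\varphi$ is a sheaf $Q$ on $V$. For $k=0,1$ we have
$$
\RHom_V(\cB(k),Q)=\RHom_W(\cB(k),[P_1\to P_0])=0.
$$
Thus $Q=0$, and so $G=0$. It follows that $\Phi(\cK)$ is a set of compact generators of $D_{qc}(S)$, which gives the last assertion.
\end{proof}

\begin{Prop}\label{GM}
If $X$ is a general GM threefold and $n\ge2$, then no mild component of $M(v)$ is inert.
\end{Prop}
\begin{proof}
Suppose that $N$ is mild and inert.

\emph{Step 1: the choice of $S$.} Let $E\in N^\circ$ and $s\ne0$. By Lemma \ref{eta}, the triangle \eqref{monad} splits. Since $E$ and $\tau E$ are nonisomorphic stable objects of the same phase, we obtain
$$
\End(\Phi E)=\CC,\qquad\Hom(\Phi\tau E,\Phi E)\xrightarrow{\ \sim\ }\End(\tau E)=\CC.
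$$
Let $a_E:\Phi\tau E\to\Phi E$ correspond to the identity, and define the scalar
$$
c(E,s)=a_E\circ a_{\tau E}\in\End(\Phi E)=\CC.
$$
The dimensions of $\Ext^i(E,E)$ and $\Ext^i(\tau E,E)$ are constant on $N^\circ$. The construction can therefore be made with \'etale local universal families, and $c$ is a regular function of $(E,s)$. As $N$ is mild, it does not depend on $E$. Replacing $s$ by $\lambda s$ multiplies $a_E$ by $\lambda$. Thus $c$ is a quadratic form in $s$, possibly zero.

The zero locus of $c$ in $(\PP^7)^\vee$ contains an irreducible hypersurface of degree at most two. By reflexivity, this hypersurface is not the dual variety of $X$ or of $W$. So we can fix $s$ with $c(s)=0$ such that $S$ and $V$ are smooth. Then $S$ is a K3 surface, and for every $E\in N^\circ$ the morphism $a_E$ is neither zero nor invertible.

\emph{Step 2: a t-structure.} Let $\phi$ be the phase of the objects of $N$. Consider the $\tau$-invariant t-structure on $\cK$ whose heart consists of the objects with phases in $(\phi-1,\phi]$. By \cite[Theorem A.1]{AJS}, the sets $\cK^{\le0}$ and $\Phi(\cK^{\le0})$ generate t-structures on $\hat\cK$ and $D_{qc}(S)$, the first of which extends the given one. The functor $\Psi$ is left t-exact by adjunction. It is right t-exact because it commutes with direct sums and $\Psi\Phi(\cK^{\le0})\subset\cK^{\le0}$ by \eqref{monad}. By Lemma \ref{cons}, it induces an exact and faithful functor between the hearts, and an object lies in the heart as soon as its image does. In particular, $\Phi E$ and $\Phi\tau E$ lie in the heart.

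\emph{Step 3: the dimension count.} The morphism $\Psi a_E:\tau E\oplus E\to E\oplus\tau E$ is neither zero nor invertible. So one of its image and its cokernel is $E$, and the other is $\tau E$. Taking the image or the cokernel of $a_E$, we obtain an object $G$ of the heart with $\Psi G\cong E$. It has no negative self-extensions, and $\End(G)\subset\End(E)=\CC$.

The graded space $\Ext^*(P,G)$ is finite-dimensional for $P\in\Phi(\cK)$, hence for all $P\in D^b(S)$ by Lemma \ref{cons}. As $S$ is smooth and projective, this implies $G\in D^b(S)$ \cite{BVdB}. Thus every point of $N^\circ$ is the image under $\Psi$ of a brick. Lemma \ref{hodge} gives $n+1\le2\lfloor n/4\rfloor+2$, which is false for $n\ge2$.
\end{proof}

\subsection{Quartic double solids}\label{sQDS}\hfill

Write $X=\{y^2=f\}\subset\PP(1,1,1,1,2)$, where $f$ is a quartic in $R=\CC[x_0,\dots,x_3]$. The functor $E\mapsto\bigoplus_{k\ge-1}R\Gamma(E(k))$ takes $D^b(X)$ to the stable category of graded maximal Cohen--Macaulay modules over $R[y]/(y^2-f)$. By Orlov's theorem \cite{Orl}, it kills $\cO$ and $\cO(1)$ and restricts to an equivalence of enhanced categories on $\cK$.

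Such a module is a pair $(F,\varphi)$, where $F$ is a graded free $R$-module of finite rank and $\varphi$ is an endomorphism of degree two with $\varphi^2=f$. A morphism $(F,\varphi)\to(F',\varphi')$ is stably zero if and only if it has the form $\varphi'h+h\varphi$, and $(F,\varphi)[1]=(F(2),-\varphi)$.

If $E\in\cK$ corresponds to $(F,\varphi)$, then $E(2)$ is sent to $(F(2),\varphi)$, because $E$ and $E(-1)$ are acyclic. The left projection of $E(2)=E\otimes K_X^{-1}$ to $\cK$ is $\tau E[1]$. Therefore
$$
\tau(F,\varphi)\cong(F,-\varphi).
$$
Write $\End_k$ for the space of degree $k$ endomorphisms of $F$, and $\{a,b\}=ab+ba$. For $q\in R_2\subset H^0(K_X^{-1})$, Serre duality shows that $\eta_q(E)$ vanishes if and only if the left projection of $q:E\to E(2)$ does. This means that $q=\{\varphi,h\}$ for some $h\in\End_0$.

The groups $\Ext^i(E,E)$ are computed by the bounded below complex
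\begin{equation}\label{cx}
\cdots\longrightarrow\End_{-2}\xrightarrow{\{\varphi,\cdot\}}\End_0\xrightarrow{[\varphi,\cdot]}\End_2\xrightarrow{\{\varphi,\cdot\}}\End_4\longrightarrow\cdots,
\end{equation}
with $\End_{2i}$ in degree $i$. Exchanging the two differentials gives a complex computing $\Ext^i(E,\tau E)$.

\begin{Prop}\label{QDS}
If $X$ is a quartic double solid, then no mild component of $M(v)$ is inert.
\end{Prop}
\begin{proof}
Suppose that $N$ is mild and inert, and let $E=(F,\varphi)\in N^\circ$. Let $\mathbf q=(q_1,\dots,q_{10})^T$ be the column of quadratic monomials.

\emph{Step 1: a quadratic form.} For $q\in R_2$, Lemma \ref{eta} gives $h\in\End_0$ with $\{\varphi,h\}=q$. Then $h^2$ commutes with $\varphi$ and defines a scalar $c_E(q)\in\End(E)=\CC$. Since $\Hom(E,\tau E)=0$, any other choice has the form $h+[\varphi,u]$ with $u\in\End_{-2}$. This changes $h^2$ by $\{\varphi,u[\varphi,u]-[h,u]\}$. So $c_E$ is a well-defined quadratic form, which is also unaffected by adding free summands to the module.

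As $\Ext^2(E,E)=0$, the scheme $Z=\{\varphi'\in\End_2\mid\varphi'^2=f\}$ is smooth at $\varphi$. Its tangent space surjects onto $\Ext^1(E,E)$, so that $Z\to N^\circ$ is a submersion near $\varphi$. The differentials of our two complexes have locally constant rank there, and $h$ can be chosen holomorphically. Thus $c_E$ is holomorphic in $E$, and hence constant on $N^\circ$. We write
$$
c_E(t^T\mathbf q)=t^TPt\qquad(t\in\CC^{10})
$$
with $P$ a constant symmetric matrix.

\emph{Step 2: higher homotopies.} There is a polynomial $\varphi(t)=\sum_{k\ge0}\varphi_k(t)$, where $\varphi_0=\varphi$ and $\varphi_k$ is homogeneous of degree $k$ in $t$ with coefficients in $\End_{2-2k}$, such that
\begin{equation}\label{hh}
\varphi(t)^2=f+t^T\mathbf q+t^TPt.
\end{equation}
Indeed, Step 1 provides $\varphi_1$ and $\varphi_2$. Suppose that \eqref{hh} holds in degrees less than $k$, where $k\ge3$. The error in degree $k$ has coefficients in $\End_{4-2k}$. It commutes with $\varphi$, because the partial sum commutes with its own square and with the right-hand side. As $\Ext^{<0}(E,E\oplus\tau E)=0$, the error has the form $-\{\varphi,\varphi_k\}$. The process terminates because $\End_l=0$ for $l\ll0$.

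\emph{Step 3: $P=0$.} For a column $g\in R_2^{10}$ we have $\varphi(g)\in\End_2$, and \eqref{hh} gives
\begin{equation}\label{shift}
\varphi(g+t)^2=(f+g^T\mathbf q+g^TPg)+t^T(\mathbf q+2Pg)+t^TPt.
\end{equation}
Let $\partial$ be a derivation of $R$ of degree zero, and write $\partial\mathbf q=D\mathbf q$. Let $\Lambda$ be any symmetric matrix with $\mathbf q^T\Lambda\mathbf q=\partial f$. The map $g\mapsto g^T\mathbf q$ is onto $R_4$. By the implicit function theorem, there is an arc $g=\epsilon\Lambda\mathbf q+O(\epsilon^2)$ with
$$
f+g^T\mathbf q+g^TPg=e^{\epsilon\partial}f.
$$
Apply $e^{-\epsilon\partial}$ to the matrix entries in \eqref{shift}. For small $\epsilon$, the constant term in $t$ defines an object $E_\epsilon\in N^\circ$. The linear and quadratic terms show that $c_{E_\epsilon}(t^TA_\epsilon\mathbf q)=t^TPt$, where
$$
A_\epsilon\mathbf q=e^{-\epsilon\partial}(\mathbf q+2Pg),\qquad A_\epsilon=1+\epsilon(2P\Lambda-D)+O(\epsilon^2).
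$$
By Step 1 we have $A_\epsilon PA_\epsilon^T=P$, and hence
\begin{equation}\label{ric}
4P\Lambda P=DP+PD^T.
\end{equation}

First take $\partial=0$. Then \eqref{ric} says that every quadric through the Veronese variety $\PP^3\subset\PP^9$ vanishes on the image of $P$. This variety is cut out by quadrics and contains no lines. So $P=uu^T$, where $u=\mathbf q(p)$ for some $p\in\CC^4$. If $p\ne0$, then \eqref{ric} forces $Du\in\CC u$ for every $\partial$. But the vectors $Du$ span the four-dimensional tangent space of the Veronese cone at $u$. Therefore $P=0$.

\emph{Step 4: rational curves.} Write $f=g^T\mathbf q$. By \eqref{hh}, the endomorphism
$$
\varphi_\mu=\mu^{-1}\varphi\big((\mu^2-1)g\big)\qquad(\mu\in\CC^*)
$$
has square $f$. For $\mu=1$ and $\mu=-1$ it gives $E$ and $\tau E$. Since stability is open and $\tau E\not\cong E$, we obtain a rational curve in $N$ through $E$. As $E\in N^\circ$ is arbitrary, $N$ is uniruled.

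On the other hand, $N$ has canonical singularities, and $K_N$ is numerically trivial by Lemma \ref{can}. So the canonical class of a projective resolution of $N$ is numerically equivalent to an effective divisor. It cannot be negative on a free rational curve, and we have a contradiction.
\end{proof}

\section{The proof of the main theorem}

We first establish the Chern class formula behind the diagonal argument. The argument itself is given in \S\ref{sdiag}, and the proof of Theorem \ref{A} is completed in \S\ref{sproof}.

\subsection{A Chern class formula}\hfill

Let $\cH$ be a perfect complex of amplitude $[0,2]$ on a smooth quasi-projective variety. Let $\Delta$ and $\Gamma$ be the loci where the fibre of $\cH$ has nonzero $H^0$ and nonzero $H^2$, respectively. Assume that they are smooth of codimension $d$ and not both empty. Along $\Delta$, assume that $\dim H^0=1$ and that the derivative of the differential identifies the normal space with $\Hom(H^0,H^1)$. Along $\Gamma$, assume likewise that $\dim H^2=1$ and that the normal space is identified with $\Hom(H^1,H^2)$. Part (ii) below is Markman's computation \cite{Mar}.

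\begin{Lem}\label{chern}
\textup{(i)} If $\Delta\cap\Gamma=\emptyset$, then $c_d(-\cH)=[\Delta]+(-1)^d[\Gamma]$.

\textup{(ii)} If $\Delta=\Gamma$ and $d$ is even, then $c_d(-\cH)=[\Delta]$.
\end{Lem}
\begin{proof}
Blow up $\Delta\cup\Gamma$, and let $D_0$ and $D_2$ be the exceptional divisors over $\Delta$ and $\Gamma$. In a minimal local model of $\cH$, each nonzero differential is given by a system of normal coordinates. So the pullback of $-\cH$ has K-theory class
$$
[\mathcal V]+[L_0\otimes\cO_{D_0}(D_0)]-[L_2\otimes\cO_{D_2}],
$$
where $\mathcal V$ is a vector bundle of rank less than $d$, and $L_0$, $L_2$ are line bundles pulled back from $\Delta$, $\Gamma$. Thus $c_d(-\cH)$ is a combination of the components of $\Delta$ and $\Gamma$. The coefficients are computed on the exceptional fibres $\PP^{d-1}$, where the $L_i$ are trivial. We may therefore use the total Chern class $c(\mathcal V)(1+D_0)(1-D_2)$.

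In case (i), the bundle $\mathcal V$ has rank $d-1$, and the term of degree $d$ is $c_{d-1}(\mathcal V)(D_0-D_2)$. The restrictions of $\mathcal V$ to the fibres of $D_0$ and $D_2$ are $T_{\PP^{d-1}}(-1)$ and its dual. Their top Chern numbers are $1$ and $(-1)^{d-1}$.

In case (ii), the rank is $d-2$, and the term of degree $d$ is $-D_0^2\,c_{d-2}(\mathcal V)$. On a fibre, $\mathcal V$ is the cohomology of $\cO(-1)\to\cO^d\to\cO(1)$, so that $c(\mathcal V)=(1-H^2)^{-1}$ for the hyperplane class $H$. The coefficient is $1$.
\end{proof}

Consider the Ext complex between a versal family and one of its stable members. Along $\Delta$, the derivative above is the Kodaira--Spencer isomorphism, so the hypothesis holds. Along $\Gamma$ it follows by Serre duality.

\begin{Lem}\label{mild}
If $n\ge4$, then every connected component $N\subset M(v)$ consisting of stable objects is mild.
\end{Lem}
\begin{proof}
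By Lemma \ref{fixed}, we only have to exclude the case where $n=4$ and $N$ contains some $\pi_*G$ with $\delta=[G]$ of square $2$. In that case $v=2w$ with $(w,w)=1$, and $\delta=\pi^*w$ by Lemma \ref{hodge}. The objects $G$ of class $\delta$ with $\pi_*G\in N$ form a smooth proper space of dimension four. Choose a smooth projective generically finite cover $T$ of one of its components, carrying a family $\cG$.

For a general member $G$ of this family, Lemma \ref{chern}(ii) shows that $c_4(-\RHom(\cG,G))$ has positive degree. By Grothendieck--Riemann--Roch, this degree depends only on the numerical class of $G$. We may therefore replace $G$ by $\pi^*E$ with $E\in M(w)$. However, the members of $\pi_*\cG$ are stable of class $2w$. By \eqref{serre}, the complex $\RHom(\cG,\pi^*E)=\RHom(\pi_*\cG,E)$ is then a vector bundle of rank two placed in degree one. Its $c_4$ vanishes, a contradiction.
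\end{proof}

\subsection{The diagonal argument}\label{sdiag}\hfill

\begin{Prop}\label{diag}
Suppose that $J$ is simple. Let $N$ be a mild component of $M(v)$ that is not inert. Then every other connected component of $M(v)$ is inert.
\end{Prop}
\begin{proof}
Put $d=n+1$. Choose a surjection $T\to N$ of finite degree $e$, with $T$ smooth and projective and carrying a family $\cE$. As $N$ is not inert, $\gamma(\cE)\ne0$. For a family $\cF$ over a smooth connected projective curve $C$, let $\cH=\RHom_X(\cE,\cF)$, a complex on $T\times C$. Integrating over $T$, we define
$$
\alpha_0(\cF)=\int_Tc_d(-\cH)\in\QQ,\qquad
\alpha_1(\cF)=\int_Tc_d(-\cH)\,\gamma(\cE)\in H^1(C,\QQ)\otimes H^3(X,\QQ).
$$
These involve $c_d(-\cH)$ only modulo the ideal generated by $H^2(C)$. Modulo this ideal we have $\ch(\cF)=\ch(v)+\gamma(\cF)$, and products of two classes from $H^1(C)$ vanish. By Grothendieck--Riemann--Roch, it follows that
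\begin{equation}\label{grr}
\alpha_0(\cF)\text{ is independent of }\cF,\qquad\alpha_1(\cF)=(1\otimes L)\gamma(\cF),
\end{equation}
where $L$ is an endomorphism of the Hodge structure $H^3(X,\QQ)$ that is independent of $C$ and $\cF$.

Let $C\subset T$ be a general complete intersection curve, and let $\cF$ be either $\cE|_C$ or $\tau\cE|_C$. By the Lefschetz theorem, $\gamma(\cF)\ne0$. Over a suitable dense open subset $C^\circ\subset C$, consider
$$
\Delta=\{(z,t)\mid\cE_z\cong\cF_t\},\qquad\Gamma=\{(z,t)\mid\cE_z\cong\tau\cF_t\}.
$$
These are disjoint, each is empty or finite \'etale of degree $e$ over $C^\circ$, and Lemma \ref{chern}(i) applies on $T\times C^\circ$. The pullback of $\gamma(\cE)$ equals that of $\gamma(\cF)$ on $\Delta$, and that of $-\gamma(\cF)$ on $\Gamma$ by Lemma \ref{can}(i). Since $H^1(C)\to H^1(C^\circ)$ is injective, we conclude that the contributions of nonempty $\Delta$ and $\Gamma$ to $(\alpha_0,\alpha_1)$ are, respectively,
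$$
e\,\big(1,\gamma(\cF)\big)\qquad\text{and}\qquad(-1)^de\,\big(1,-\gamma(\cF)\big).
$$

Suppose that $\tau N\ne N$. Then only $\Delta$ contributes for $\cE|_C$, and only $\Gamma$ for $\tau\cE|_C$. Comparing the values of $\alpha_0$ shows that $d$ is even. Comparing those of $\alpha_1$ then shows that $1\otimes L$ multiplies $\gamma(\cE|_C)$ both by $e$ and by $-e$. This is absurd, so $\tau N=N$. For $\cF=\cE|_C$ we obtain
\begin{equation}\label{values}
\alpha_0(\cF)=\big(1+(-1)^d\big)e,\qquad\alpha_1(\cF)=\big(1-(-1)^d\big)e\,\gamma(\cF).
\end{equation}

Now suppose that $\cF'$ is a family over a curve in another component, with $\gamma(\cF')\ne0$. A nonzero morphism between semistable objects of class $v$ and the same phase, one of them stable, is an isomorphism. By \eqref{serre}, the complex $\RHom_X(\cE,\cF')$ is therefore a vector bundle of rank $d-1$ placed in degree one. Hence $\alpha_0(\cF')=0$ and $\alpha_1(\cF')=0$. By \eqref{grr}, the kernel of $L$ is nonzero, and so $L=0$ because $J$ is simple. Thus $\alpha_0$ and $\alpha_1$ vanish identically. This contradicts \eqref{values} for either parity of $d$.
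\end{proof}

\subsection{The proof of the main theorem}\label{sproof}\hfill

\begin{Prop}\label{vg}
If $X$ is very general, then every $M(v)$ is connected and not inert.
\end{Prop}
\begin{proof}
In both families, the vanishing cycles span $H^3(X,\QQ)$ and are conjugate under monodromy. For GM threefolds this is Lefschetz theory on $W$, which has no odd cohomology; for double solids see \cite{Cle,CT}. The monodromy is therefore Zariski dense in the symplectic group \cite[\S4.4]{Del}, and $J$ is simple for very general $X$.

We take the following small cases from the literature. For a quartic double solid, the autoequivalence induced by $-\otimes\cO(1)$ preserves stability and rotates the lattice by a right angle, so that one class of each square suffices.
\begin{itemize}
\item Let $n=1$. Then $M(v)$ is a smooth connected surface of general type. See \cite{PY,Wel} for double solids and \cite{JLLZ,DIM} for GM threefolds. It is not inert by Lemma \ref{can}(ii).
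\item Let $n=2$ and let $X$ be a double solid. Then $M(v)$ is the union of two threefolds meeting along a K3 surface, and $\AJ$ is generically an embedding on one of them \cite[\S5]{APR}.
\end{itemize}

In all other cases, a connected component consisting of stable objects is mild. This is Lemma \ref{mild} if $n\ge4$. If $n=2$ and $X$ is a GM threefold, then $M(v)$ is smooth by \cite[Theorem 1.3]{PPZ}. Such a component is not inert, by Propositions \ref{GM} and \ref{QDS}.

Write $v=mv_0$ with $v_0$ primitive, and argue by induction on $m$. If $m=1$, then all points are stable, and Proposition \ref{diag} shows that there is only one component. If $m>1$, then the strictly semistable locus is the union of the images of the direct sum maps
$$
M(kv_0)\times M((m-k)v_0)\longrightarrow M(v),\qquad0<k<m.
$$
These images are connected by induction, and all contain the image of $M(v_0)^m$. So they lie in a single connected component. This component is not inert, as we see by varying one summand in $M(v_0)$. Any other component would consist of stable objects, and so would be mild and not inert. Proposition \ref{diag} excludes this.
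\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{normal}, it remains to prove connectedness for arbitrary $X$. Each of the two families of threefolds has an irreducible parameter space. Hence $X$ is a fibre of a smooth family over a smooth connected curve $B$ whose very general fibre satisfies Proposition \ref{vg}.

Consider the relative moduli stack of \S\ref{sfacts}(c). By deformation theory its irreducible components have dimension at least $n+1$. Its fibres have dimension $n$ by Proposition \ref{normal}, so every irreducible component dominates $B$. Let $M\to B'\to B$ be the Stein factorisation of its reduced good moduli space. Then $B'$ is reduced and finite over $B$, all its components dominate $B$, and its very general fibre is a point. As $B$ is normal, $B'=B$. Thus all fibres of $M\to B$ are connected.
\end{proof}

\section{The Kodaira dimension}\label{sKod}

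We now deduce Theorem \ref{B}. We use the following fact from \cite[\S2.2]{LLPZ}. Let $E_1$ and $E_2$ be stable objects whose classes form a basis of $K_{\mathrm{num}}(\cK)$ and whose phases satisfy $\phi_1<\phi_2<\phi_1+1$. Then every nonsplit extension of $E_2$ by $E_1$ is stable.

\begin{proof}[Proof of Theorem \ref{B}]
Since $v$ is primitive, all points of $M(v)$ are stable, and (i) follows from Lemma \ref{fixed}. The map $\AJ$ is a morphism, because $M(v)$ is normal and $\AJ$ is holomorphic on a smooth projective cover carrying a family.

By Lemma \ref{can}, we have $K_{M(v)}\equiv2\AJ^*\Theta$. This class is nef of numerical dimension $r=\dim\AJ(M(v))$, so the Kodaira dimension is at most $r$. Let $\widetilde M$ be a projective resolution. By (i), the class $K_{\widetilde M}$ is numerically equivalent to the sum of the pullback of $2\Theta$ and an effective divisor. This sum has Iitaka dimension at least $r$. By \cite[Theorem 3.1]{CP}, we have $\kappa(\widetilde M)\ge\kappa(K_{\widetilde M}+L)$ for every numerically trivial line bundle $L$. This proves (ii).

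For (iii), choose an orthonormal basis of the lattice in which $v=(a,b)$ with $a\ge b\ge0$. First let $X$ be very general. We show by induction on $a$ that every primitive class of this form satisfies
$$
\dim\AJ(M(v))\ge\min(a,10).
$$
For $a=1$ this is Proposition \ref{vg}. For $a>1$, the Farey neighbours of $b/a$ give a decomposition $v=v_1+v_2$, where the $v_i=(a_i,b_i)$ form a basis and satisfy $a_i\ge b_i\ge0$. In particular, $(v_1,v_2)>0$. Order them and choose their phases so that $\phi_1<\phi_2<\phi_1+1$. For any $E_i\in M(v_i)$, the group $\Ext^k(E_2,E_1)$ vanishes unless $k\in\{1,2\}$, and $\chi(E_2,E_1)<0$. So there is a nonsplit extension, and it is stable. Hence $\AJ(M(v))$ contains a translate of
$$
\AJ(M(v_1))+\AJ(M(v_2)).
$$
In the simple abelian variety $J$, subvarieties satisfy $\dim(Y_1+Y_2)=\min(\dim Y_1+\dim Y_2,10)$; see \cite[Chapter 8]{Deb}. This completes the induction. If $n>162$, then $a\ge10$, and $\AJ$ is surjective.

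For arbitrary $X$, take a family over $B$ as in the proof of Theorem \ref{A}. The relative Abel--Jacobi map takes values in a torsor under the relative intermediate Jacobian. Its image is closed because $M\to B$ is proper, and it contains the very general fibre. It therefore contains every fibre.
\end{proof}

\end{document}
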